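\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bfz}{\mathbb{Z}}
\newcommand{\bfr}{\mathbb{R}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Diffeomorphic contractible Stein fillings]
{Contact 3-manifolds with infinitely many diffeomorphic contractible Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct contact homology spheres with infinitely many pairwise
non-diffeomorphic contractible Stein fillings, each of which underlies infinitely
many fillings that are pairwise not deformation equivalent. In particular, a compact
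contractible 4-manifold can carry infinitely many inequivalent Stein structures.
The fillings differ by torus twists, and we separate them using Seiberg--Witten
invariants and the slice Bennequin inequality in finite covers of the boundary.
\end{abstract}
\maketitle

\section{Introduction}\label{first}

A {\em Stein domain\/} is a regular sublevel set of an exhausting, strictly
plurisubharmonic function on a complex surface. It is a {\em Stein filling\/} of the
contact structure formed by the complex tangencies of its boundary. Two fillings are
{\em deformation equivalent\/} if, after they are identified by some diffeomorphism,
their symplectic forms can be joined by a path of symplectic forms with convex
boundary. A homotopy of Stein structures provides such a path. By Gray's theorem,
deformation equivalent fillings are related by a diffeomorphism which restricts to a
contactomorphism of the boundaries.

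Ozbagci and Stipsicz \cite{OS} found infinitely many contact 3-manifolds with
infinitely many non-diffeomorphic Stein fillings; see also Smith \cite{Sm}. It has
since been shown that the fillings in such a family can be simply connected and
homeomorphic \cite{AEMS}, have $b_2=2$ \cite{AY}, or have unbounded Euler
characteristic \cite{BV}. More recently, there are examples with planar boundary
\cite{Ba}, examples consisting of rational homology balls \cite{Oz}, and examples
consisting of exotic contractible manifolds \cite{HS}. In all these papers the
fillings differ already as smooth manifolds. Iida \cite{Ii}, answering a question
attached to Problem~4.96 of the K3 list, obtained from a fake projective plane
{\em two\/} diffeomorphic Stein fillings of one contact manifold which have the same
first Chern class and are not Weinstein deformation equivalent. They are not simply
connected, and their spin$^c$ structures differ.

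We show that there can be infinitely many smooth types, and infinitely many fillings
of each smooth type, even among contractible fillings.

\begin{theorem}\label{main}
There are infinitely many pairwise non-diffeomorphic integral homology spheres $Y$,
each carrying a contact structure $\xi$ with Stein fillings $X_{m,n}$ $(m,n\geq 1)$
such that
\begin{enumerate}
\item all $X_{m,n}$ are contractible and homeomorphic to each other;
\item $X_{m,n}$ is diffeomorphic to $X_{m',n'}$ iff $m=m'$;
\item if $(m,n)\neq (m',n')$, then no diffeomorphism $X_{m,n}\to X_{m',n'}$ restricts
to a contactomorphism of the boundary. In particular, no two of these fillings are
deformation equivalent.
\end{enumerate}
If $Y$ is not required to be a homology sphere, then ``contractible'' can be replaced
by ``homotopy equivalent to $\mathcal K$'' for any finite connected 2-complex
$\mathcal K$.
\end{theorem}

The last statement covers the homotopy type of every Stein surface with boundary.
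Fixing $m$ we get the following.

\begin{corollary}\label{cor}
There is a compact contractible smooth 4-manifold with infinitely many Stein
structures which have contactomorphic boundaries, and no two of which are homotopic
through Stein structures, even after applying a diffeomorphism.
\end{corollary}

In high dimensions Euclidean space itself has infinitely many Stein structures of
finite type \cite{Mc}, while the 4-ball has only one up to diffeomorphism and
homotopy \cite{CE}. On a contractible manifold all almost complex structures inducing
a given orientation are homotopic, so no characteristic class distinguishes our
examples.

The manifold $Y$ is the union of two one-cusped hyperbolic manifolds. An essential
torus is unavoidable in Theorem~\ref{main}, since an atoroidal manifold has only
finitely many tight contact structures up to isotopy \cite{CGH}. The twist $\psi$
along this torus extends to a diffeomorphism $X_{m,n}\to X_{m,n+1}$. In
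Section~\ref{second} we show that a diffeomorphism which changes $n$ essentially has
to involve $\psi$. In Section~\ref{third} we show that no nonzero power of $\psi$ is
isotopic to a contactomorphism. We do not decide whether the completions of the
fillings are symplectomorphic; see Remark~\ref{limits}.

Several ingredients are borrowed. The smooth input is Gompf's infinite order cork
\cite{G2}, which Teng \cite{Te} showed to be Stein. Regluing a Stein cobordism by a
contact torus twist goes back to Akbulut and Yasui \cite{AY}, and removing boundary
symmetries with a homology cobordism goes back to Akbulut and Ruberman \cite{AR}.
Proposition~\ref{slice} is a 4-dimensional substitute for the bounds of Kanda
\cite{Ka} and Giroux \cite{Gi} on the twisting of Legendrian knots in circle bundles.
Its advantage is that it survives handle attachments.

\section{Torus twists on thickened knot exteriors}\label{second}

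\begin{definition}
Let $T\times[0,1]$ be a collar of a torus $T=\bfr^2/\bfz^2$ in a 3-manifold, and let
$v\in H_1(T;\bfz)$. The {\em twist along $T$ in the direction $v$\/} is given on the
collar by $(x,r)\mapsto (x+\rho(r)v,r)$, where $\rho=0$ near $0$ and $\rho=1$ near
$1$. It is the identity elsewhere.
\end{definition}

Cutting a 4-manifold along a hypersurface and regluing by such a twist changes it
only in a neighborhood of the collar.

Let $E_*$ be the exterior of the figure-eight knot. Let $G$ be obtained from
$E_*\times I$ by attaching a 2-handle with framing $-1$ along a meridian in
$\partial E_*\times I$. This is the manifold $C(1,1;-1)$ of \cite{G2}.

\begin{theorem}[Gompf \cite{G2}]\label{gompf}
There is an orientation-preserving embedding of $G$ into a manifold $Z$, the $K3$
surface or a blow-up of it, with the following property. Cut out $G$ and reglue it by
the $k$-th power of the twist along $\partial E_*\times\{\mathrm{pt}\}$ in the
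direction of the longitude. The result $Z_k$ is obtained from $Z$ by Fintushel--Stern
knot surgery on an elliptic fiber, using the twist knot with $k$ full twists.
\end{theorem}

For a closed simply connected 4-manifold $W$ with $b_2^+>1$, let $\|W\|$ be the
largest absolute value of its Seiberg--Witten invariants. This number is unchanged by
blowing up and by connected sum with a homotopy sphere (cf.\ \cite{KMT}). By
\cite{FS}, $\|Z_k\|$ is the largest absolute value of a coefficient of the Alexander
polynomial of the twist knot. For $k\geq1$ it is $2k+1$ or $2k-1$, depending on the
sign convention for the twist. With either convention,
\begin{equation}\label{norm}
\|Z_1\|<\|Z_2\|<\|Z_3\|<\cdots .
\end{equation}

We now describe our building block. Let $R$ be a disk with three holes, with outer
boundary $\partial_0R$ and inner boundary circles $\partial_1R,\partial_2R,
\partial_3R$. The exterior of the connected sum of three figure-eight knots is
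$$E=(R\times S^1)\cup E_1\cup E_2\cup E_3 .$$
Here $E_i$ is a copy of $E_*$ with longitude $\partial_iR\times\{\mathrm{pt}\}$ and
meridian $\{\mathrm{pt}\}\times S^1$. Put $I=[-L,L]$, where $L$ is a large constant,
and $V=E\times I$. The surface
$$F=(R\times\{\pm L\})\cup(\partial_0R\times I)$$
is a sphere with six holes, and $\partial V$ is the union of $F\times S^1$ and six
copies of $E_*$. The circle $\Gamma=\partial_0R\times\{0\}$ cuts $F$ into an upper
half $R_+$ and a lower half $R_-$, both copies of $R$.

Fix $z\in\Gamma$. Let $X_0$ be obtained from $V$ by attaching a 2-handle along
$\delta=\{z\}\times S^1$, with framing $-1$ relative to the product framing. Since
$V$ is a homology circle and $\delta$ normally generates $\pi_1(V)$, the manifold
$X_0$ is contractible. Put $Y_0=\partial X_0$. The surgery turns $F\times S^1$ into a
principal circle bundle $N\subset Y_0$ over $F$, changing the relative Euler number
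by $\pm1$.

For $i=1,3$ let $\gamma_i\subset R\times\{L\}$ be a curve parallel to $\partial_iR$.
Let $b\subset R$ be an arc with ends on $\partial_0R$ which separates the second hole
from $\gamma_1$ and $\gamma_3$. Let $\gamma\subset F$ be the band sum of
$\partial(b\times I)$ with a parallel copy of $\gamma_1$ along an arc in
$R\times\{L\}$. We take $\gamma$ disjoint from $\gamma_1$, $\gamma_3$ and $z$. The arc
$\gamma\cap R_-$ separates the second hole from the other two, and $\gamma\cap R_+$
separates the third hole from the other two. Hence the geometric intersection number
$i(\gamma,\Gamma)$ is $2$. The torus $P=\gamma\times S^1$ separates $Y_0$.

Writing $t_\sigma$ for the right-handed Dehn twist along $\sigma\subset F$, we have
three torus twists of $Y_0$ with disjoint supports:
$$\phi=t_{\gamma_1}\times\mathrm{id},\qquad \chi=t_{\gamma_3}\times\mathrm{id},\qquad
\psi=t_{\gamma}\times\mathrm{id}.$$
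Let $\nu$ be the twist along $P$ in the direction of the fiber, supported in the same
collar as $\psi$. Every twist along $P$ is isotopic to some $\psi^k\nu^l$.

\begin{lemma}\label{extend}
The maps $\phi^{-1}\psi$ and $\nu$ extend to diffeomorphisms of $X_0$.
\end{lemma}

\begin{proof}
The curves $\gamma_1$, $\gamma$ and $\partial(b\times I)$ bound a pair of pants in
$F$. Add the disk $b\times I$ to it and push the interior inwards. This gives a
properly embedded annulus in $R\times I$ with boundary $\gamma_1\cup\gamma$. The Dehn
twist of $R\times I$ along this annulus restricts to $t_{\gamma_1}^{-1}t_\gamma$ on
the boundary. Its product with $\mathrm{id}_{S^1}$ extends by the identity to $X_0$.

The second claim is the fishtail trick; compare \cite{G3,RR}. Take an annulus in $F$
with core isotopic to $\gamma$ and with $z$ in its interior, and let
$\gamma',\gamma''$ be its boundary curves. The map $t_{\gamma'}t_{\gamma''}^{-1}$ is
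isotopic to $\mathrm{id}_F$ relative to $\partial F$, so its product with
$\mathrm{id}_{S^1}$ extends over $V$. This product is the identity near $\delta$, so
it extends over $X_0$. In $N$ the tori over $\gamma'$ and $\gamma''$ are parallel, and
because of the surgery the two twisting directions differ by one fiber. So the
resulting map of $Y_0$ is isotopic to $\nu^{\pm1}$.
\end{proof}

Next we attach a cobordism which keeps the torus $P$ and destroys all other essential
tori. We may assume that $\mathcal K$ is the complex of a finite presentation. In the
contractible case we use the empty presentation.

Remove from $Y_0$ an open collar of $P$ containing the supports of $\psi$ and $\nu$.
Call the two remaining pieces the {\em sides}. To each side attach a 1-handle, and to
the first side attach one more 1-handle for each generator of the presentation. Each
1-handle is attached inside a small ball, so it gives an $S^1\times S^2$ summand with
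a loop $x_i=S^1\times\{\mathrm{pt}\}$. In the enlarged sides choose a link $\Lambda$
as follows. Two of its components are homotopic to the loops $x_1,x_2$ of the first
two 1-handles. The others are homotopic to the relators, written as words in the
remaining $x_i$.

By Myers' theorem \cite{My}, a nonempty link in a compact connected orientable
3-manifold with torus boundary is homotopic to a link with hyperbolic complement. We
choose $\Lambda$ with hyperbolic complement in both sides. Attach 2-handles along
$\Lambda$, and let $C$ be the resulting cobordism from $Y_0$ to a 3-manifold $Y$.
{\em From now on all framings on $\Lambda$ are assumed to be sufficiently negative.}

There is a retraction $C\to Y_0$ killing the $x_i$, and $C/Y_0\simeq\mathcal K$. The
twists $\psi$ and $\nu$ extend over $C$ as products, and we use the same letters for
the induced twists along $P\subset Y$.

\begin{lemma}\label{mcg}
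The subgroup $\mathcal T=\{\psi^k\nu^l\}$ has finite index in
$\pi_0\mathrm{Diff}(Y)$. As the framings vary, $Y$ takes infinitely many
diffeomorphism types.
\end{lemma}

\begin{proof}
By Thurston's Dehn surgery theorem \cite{Th}, both components of $Y-P$ are
hyperbolic. As the framings tend to $-\infty$, their total volume converges to that
of the link complements and stays strictly smaller. Since $P$ is the only torus in
the JSJ decomposition of $Y$, this volume is an invariant of $Y$, and the second
claim follows. Every incompressible torus in $Y$ is isotopic to $P$. The first claim
now follows from Johannson's theorem \cite{Jo} that torus twists generate a finite
index subgroup of the mapping class group of a closed Haken manifold.
\end{proof}

For $m,n\in\bfz$ define
$$X_{m,n}=X_0\cup_{\chi^m\phi^n}C,$$
where $x\in\partial X_0$ is glued to $\chi^m\phi^n(x)\in Y_0\subset C$. Each
$X_{m,n}$ has boundary $Y$ and is homotopy equivalent to $\mathcal K$. By Freedman's
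work \cite{Fr}, every diffeomorphism of $Y_0$ extends to a homeomorphism of the
contractible manifold $X_0$. Hence the $X_{m,n}$ are all homeomorphic.

\begin{lemma}\label{diffeo}
There is a diffeomorphism $X_{m,n}\to X_{m,n+k}$ which restricts to $\psi^k\nu^l$
on $Y$, for all $k,l\in\bfz$.
\end{lemma}

\begin{proof}
On $C$ use the extension of $\psi^k\nu^l$. On $\partial X_0$ this induces
$(\chi^m\phi^{n+k})^{-1}\psi^k\nu^l\chi^m\phi^n=(\phi^{-1}\psi)^k\nu^l$, which extends
over $X_0$ by Lemma~\ref{extend}.
\end{proof}

\begin{proposition}\label{relative}
Suppose that a diffeomorphism $X_{m,n}\to X_{m',n'}$ restricts on $Y$ to a map
isotopic to the identity. If $m,m'\geq1$ then $m=m'$, and if $n,n'\geq1$ then $n=n'$.
\end{proposition}

\begin{proof}
We prove the statement about $n$. The argument does not involve $P$, so the statement
about $m$ follows by interchanging the first and third holes.

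First we embed $X_0$ in $Z$. Cut $R$ along an arc separating $\gamma_1$ and $z$ from
the second hole and $\gamma_3$. This gives
$$X_0=G\cup_{B\times I}(E'\times I),$$
where $E'$ is the exterior of the sum of two figure-eight knots and
$B\subset\partial E'$ is a meridional annulus. The map $\phi$ is the twist of
Theorem~\ref{gompf} or its inverse, and $\chi$ is supported in
$\mathrm{int}\,E'\times\{L\}$.

The exterior $U$ of the 1-twist-spin of this composite knot contains $E'\times S^1$.
Hence it contains a copy of $E'\times I$ which meets $\partial U$ in the tubular
neighborhood $B\times I$ of a meridian. By Zeeman's theorem \cite{Ze} a 1-twist-spun
knot is trivial, so $(U,B\times I)\cong(S^1\times D^3,S^1\times D^2)$ with
$D^2\subset\partial D^3$. We can therefore place $U$ in an outer collar of $G$, and we
get
$$G\subset X_0\subset G\cup_{B\times I}U\subset Z.$$

Let $Z_{m,n}$ be the result of regluing $X_0\subset Z$ by $\chi^m\phi^n$. As $X_0$ is
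contractible, $Z_{m,n}$ is simply connected and has the homology of $Z$. The regluing
consists of two modifications in disjoint regions. The one given by $\phi^n$ turns $Z$
into $Z_n$, with a suitable sign convention. The other takes place inside $U$. Since
$Z_n$ is simply connected, $U\cong S^1\times D^3$ lies in a 4-ball of $Z_n$. Thus
$Z_{m,n}$ is the connected sum of $Z_n$ and a homotopy sphere, and
$\|Z_{m,n}\|=\|Z_n\|$.

Next we embed $C$ in a blow-up of $Z-\mathrm{int}\,X_0$. Embed its 1-handles in a
collar of $Y_0$ as parts of cancelling pairs. Then every $x_i$, and hence every
component of $\Lambda$, is null-homotopic in the rest of $Z$. So the components of
$\Lambda$ bound generically immersed disks there. Blowing up all double points, of
either sign, makes the disks embedded and disjoint. Their neighborhoods are 2-handles
attached along $\Lambda$ with certain framings, and blowing up a further point of a
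disk lowers its framing by one. So for all sufficiently negative framings the
embedding of $X_0$ extends to an embedding of $X_{0,0}$ in a blow-up of $Z$.

Let $Q$ be the closure of the complement of $X_{0,0}$. Then $X_{m,n}\cup_YQ$ is a
blow-up of $Z_{m,n}$. The hypothesis gives
$X_{m,n}\cup_YQ\cong X_{m',n'}\cup_YQ$, so $\|Z_n\|=\|Z_{n'}\|$. By \eqref{norm},
$n=n'$.
\end{proof}

\section{Stein structures on thickened knot exteriors}\label{third}

We will use two standard facts. First, attaching Weinstein 1- and 2-handles to a Stein
domain yields a Stein domain; a 2-handle is attached along a Legendrian knot with
framing one less than the contact framing \cite{El,G1,CE}. The second is the slice
Bennequin inequality.

\begin{theorem}[\cite{AM,LM}]\label{benn}
If a Legendrian knot in the boundary of a Stein domain bounds a smoothly embedded disk
in the domain, then its contact framing is strictly smaller than the framing induced
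by the disk.
\end{theorem}

We denote the generator of a circle action by $\partial_t$. The next lemma is due to
Lutz \cite{Lu}.

\begin{lemma}\label{lutz}
Let $\alpha_0,\alpha_1$ be positive invariant contact forms on a principal circle
bundle over a compact surface. Assume that they agree near the boundary, and that the
functions $u_i=\alpha_i(\partial_t)$ have the same sign at every point. Then
$\ker\alpha_0$ and $\ker\alpha_1$ are isotopic relative to a neighborhood of the
boundary.
\end{lemma}

\begin{proof}
Locally $\alpha_i=u_i\,dt+\beta_i$, and the contact condition reads
$u_i\,d\beta_i+\beta_i\wedge du_i>0$. So the $u_i$ vanish transversely, and after
multiplying $\alpha_1$ by a positive function we have $u_0=u_1$. The condition is then
convex in $\beta_i$, and Gray's theorem applies to the linear interpolation.
\end{proof}

The figure-eight knot is fibered, so the projection $R\times S^1\to S^1=\bfr/\bfz$
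extends to a fibration $t\colon E\to S^1$. As in the Thurston--Winkelnkemper
construction, choose a 1-form $\beta$ on $E$ such that $d\beta$ is positive on the
fibers, $\beta|_{R\times S^1}$ is pulled back from $R$, and $\beta=s\,d\theta$ near
$\partial E$. Here $(s,\theta)\in(1-\varepsilon,1]\times\bfr/\bfz$ are collar
coordinates at $\partial_0R$. With $p$ the coordinate on $I$, put
$$\lambda=\beta+p\,dt \quad\text{on } V=E\times I.$$
Round the corners of $V$ in the $(s,p)$-plane. For large $L$ the form $\lambda$
restricts to a contact form on $\partial V$.

The map $(t,p)$ is a Lefschetz fibration of $V$ over an annulus, with bounded fibers
and no critical points. On the boundary, $d\lambda$ is positive on the interiors of
the pages. On the spine $\{s=1\}$ the contact form is $d\theta+p\,dt$, with Reeb field
$\partial_\theta$. So the contact structure is supported by the spinal open book of
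this fibration. An allowable Lefschetz fibration over any compact surface with
boundary is a Stein filling of the contact structure supported in this way
\cite{BV,LVW}. Hence $V$ is a Stein filling of $(\partial V,\ker\lambda)$.

The circle $\delta$ is Legendrian, and its contact framing is the product framing. So
$X_0$ is a Stein domain. We attach its 2-handle equivariantly, using the diagonal
action of $SO(2)$ on Weinstein's model handle in $\bfr^2\times\bfr^2$. On both the old
and the new solid torus this action is free, the quotient is a disk, and the value of
the contact form on $\partial_t$ changes sign exactly along a diameter. So
$(Y_0,\xi_0=\ker\alpha)$ has the following description.
\begin{itemize}
\item[(a)] $Y_0=E_+\cup_AE_-$, where $E_\pm$ are copies of $E$, glued along their
boundaries by the Dehn twist $A(\theta,t)=(\theta,t\pm\theta)$. The sign is fixed and
plays no role.
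\item[(b)] On $E_\pm$, outside a collar of the boundary, $\alpha=\beta\pm L\,dt$.
\item[(c)] On $N=(R_+\times S^1)\cup_A(R_-\times S^1)$ the form $\alpha$ is invariant,
and $\alpha(\partial_t)$ has sign $\pm$ over $R_\pm-\Gamma$.
\end{itemize}

Call a knot in a circle bundle {\em horizontal\/} if it is a section over a simple
closed curve in the base. The field $\partial_t$ gives it the {\em vertical framing}.
The knot
$$\ell=\{s=1,\ p=1,\ t=-\theta\}\subset N$$
is horizontal over a curve parallel to $\Gamma$. It is Legendrian, and its contact
framing is the vertical one because $\partial_t$ is transverse to $\xi_0$ along it.

Attach the 1-handles of $C$ as Weinstein handles away from $\ell$. Isotope $\Lambda$
within the sides to a Legendrian link disjoint from $\ell$. After stabilizing
$\Lambda$, any sufficiently negative framings are realized by Weinstein 2-handles.
This makes $C$ a Weinstein cobordism from $(Y_0,\xi_0)$ to a contact manifold
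$(Y,\xi)$. By Lemma~\ref{lutz}, $\phi$ and $\chi$ are isotopic, within their collars,
to contactomorphisms of $\xi_0$. We use these contactomorphisms for the gluing. Then
{\em every $X_{m,n}$ is a Stein filling of $(Y,\xi)$.}

We next show that $\psi$ cannot be made a contactomorphism. For this we need covers of
$E$, which we assemble by Hempel's method \cite{He}. For an odd integer $h\geq3$, let
$\wt R\to R$ be the regular cover with deck group $H_1(R;\bfz_h)=\bfz_h^3$. The
{\em outer\/} boundary circles of $\wt R$ are those lying over $\partial_0R$, and the
others are called {\em inner}.

\begin{lemma}\label{cover}
There is a connected finite cover $q\colon\wt E\to E$ such that every component of
$q^{-1}(R\times S^1)$ is the product of $\wt R\to R$ and the $h$-fold cover of $S^1$.
\end{lemma}

\begin{proof}
Every boundary circle of $R$ has order $h$ in $H_1(R;\bfz_h)$. So in the product cover
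each boundary torus of $R\times S^1$ has $h^2$ preimages, all corresponding to the
subgroup $h\bfz^2\subset\bfz^2$.

Let $\omega=(-1+\sqrt{-3})/2$. Riley's representation
$\pi_1(E_*)\to PSL_2(\bfz[\omega])$ \cite{Ri} sends the meridian and the longitude to
the translations by $1$ and by $\pm2\sqrt{-3}=\pm(2+4\omega)$. Since $h$ is odd,
$k+l(2+4\omega)$ is divisible by $h$ only if both $k$ and $l$ are. Reduction modulo
$h$ therefore gives a finite regular cover of $E_*$ whose boundary tori, say $w$ of
them, all correspond to $h\bfz^2$.

Take $w$ copies of the product cover and $h^2$ copies of this cover of each $E_i$.
Glue their boundary tori in pairs by isomorphisms of covers, and take a component of
the result.
\end{proof}

\begin{proposition}\label{slice}
Let $c\subset N$ be a horizontal knot whose projection $\bar c\subset F$ satisfies
$i(\bar c,\Gamma)>0$. Then there are a Stein domain $\wt X$, a finite covering
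$\pi\colon\partial\wt X\to Y_0$ and a knot $\wt c$ mapped diffeomorphically onto $c$,
such that
\begin{enumerate}
\item $\pi^*\xi_0$ is isotopic to the contact structure of $\partial\wt X$, and
\item $\wt c$ bounds a smoothly embedded disk in $\wt X$ which induces the lift of the
vertical framing of $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Isotope $c$ so that $\bar c$ meets $\Gamma$ minimally and misses $z$. Then $c$ is a
cyclic concatenation $a_1b_1\cdots a_jb_j$ with $j\geq1$, where
$a_i\subset R_+\times S^1$ and $b_i\subset R_-\times S^1$ are sections over essential
arcs. Fix an odd $h\geq 3$ with $h^2>4j$, and let $q$ be as in Lemma~\ref{cover}.

\medskip\noindent{\em The domain.}
On each boundary torus of $\wt E$ choose coordinates in which
$q(\theta,t)=(h\theta,ht)$. The manifold $\wt E\times I$ is a finite cover of $V$, so
it is a Stein domain. For each boundary torus of $\wt E$, attach one Weinstein handle
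equivariantly along a lift of $\delta$, and call the result $\wt X$. The local model
at each boundary torus is the same as for $X_0$, up to a constant factor in the
contact form. Therefore $\partial\wt X=\wt E_+\cup_A\wt E_-$, and its contact form
$\wt\alpha$ satisfies (b) and (c) with $q^*(\beta\pm L\,dt)$ in place of
$\beta\pm L\,dt$. Note that $q$ commutes with $A$.

Fix one component $\wt R\times S^1$ of $q^{-1}(R\times S^1)$. Let
$\wt R_\pm\times S^1$ be its copies in $\wt E_\pm$.

\medskip\noindent{\em Lifting the arcs.}
The outer boundary circles of $\wt R$ are indexed by the group
$\bfz_h^3/\langle(1,1,1)\rangle$ of order $h^2$. An essential arc in $R$ with ends on
$\partial_0R$ separates one hole from the other two. Its lifts therefore join the
circle $x$ to the circle $x+v$, where $x$ is arbitrary and $v\neq0$ is the class of a
standard basis vector or its negative. Each circle that we wish to avoid excludes at
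most two values of $x$. As $h^2>4j$, we can successively choose lifts
$\wt a_1,\dots,\wt a_j\subset\wt R_+\times S^1$ whose $2j$ endpoints lie on $2j$
different boundary tori. Choose lifts $\wt b_1,\dots,\wt b_j\subset\wt R_-\times S^1$
with the same property.

\medskip\noindent{\em The disk.}
Let $\bar b_i\subset\wt R$ be the projection of $\wt b_i$. Cutting $\wt R$ along these
arcs leaves a connected surface, in which they lie on different boundary circles. So
we can join an interior point to the left sides of $\bar b_1,\dots,\bar b_j$ by
otherwise disjoint paths, which leave the point in this counterclockwise order.
Thickening the paths gives an embedded polygon $\Pi\subset\wt R$ with consecutive
sides
$$\bar a'_1,\ \bar b_1,\ \dots,\ \bar a'_j,\ \bar b_j .$$
Here $\bar a'_i$ is a properly embedded arc from the end of $\bar b_{i-1}$ to the
beginning of $\bar b_i$, with indices taken modulo $j$.

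The arcs $\bar a'_i\times\{L\}$ and $\bar b_i\times\{-L\}$, together with the segments
over the corners of $\Pi$, form a simple closed curve on the boundary of the ball
$\Pi\times I$. This curve bounds a properly embedded disk $\Delta\subset\wt R\times I$,
and it misses the points over which the handles are attached.

Choose sections $a'_i\subset\wt R_+\times S^1$ over the $\bar a'_i$ so that
$\wt c=a'_1\wt b_1\cdots a'_j\wt b_j$ is a closed curve. By changing $a'_1$ we can make
the winding number of $\wt c\subset\partial\Delta\times S^1$ around the second factor
equal to zero. Then $\wt c$ bounds a section of $\Delta\times S^1\subset\wt X$. This
section is an embedded disk with normal field $\partial_t$, so it induces the vertical
framing.

\medskip\noindent{\em The covering.}
Corresponding endpoints of $a'_i$ and $\wt a_i$ have the same image under $q$. In both
systems of arcs the endpoints lie on $2j$ different tori, and these tori are isomorphic
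regular covers of $\partial E$. So there is a diffeomorphism of the union of the outer
boundary tori of $\wt R_+\times S^1$ which commutes with $q$ and takes the endpoints of
each $a'_i$ to those of $\wt a_i$. It permutes the tori by translations.

We extend this map to a bundle automorphism $\Theta$ of $\wt R_+\times S^1$ which is
the identity near the inner boundary and satisfies $\Theta(a'_i)=\wt a_i$. On the base
the extension exists, and preserves orientation, by the classification of surfaces:
cutting $\wt R$ along either system of arcs gives connected surfaces of the same type,
with matching boundary patterns. To lift it we need a map $\wt R\to S^1$ with
prescribed constant values on the boundary circles and prescribed values on the arcs.
The only obstruction is the total degree on the boundary of the cut surface. It
vanishes, because each arc occurs twice with opposite orientations.

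Extend $\Theta$ by the identity to $\wt E_+$, and define
$$\pi=q\circ\Theta\ \text{ on }\wt E_+,\qquad \pi=q\ \text{ on }\wt E_- .$$
We take $\Theta$ to be a product in the boundary collars. Then $q\circ\Theta=q$ near
$\partial\wt E_+$, so $\pi$ is a well-defined covering map. It maps $\wt c$
diffeomorphically onto $c$ and respects vertical framings, which proves (2).

The forms $\pi^*\alpha$ and $\wt\alpha$ agree outside the circle bundle $\pi^{-1}(N)$
and near its boundary. On this bundle both are invariant, and by (c) their values on
$\partial_t$ have the same sign. Lemma~\ref{lutz} gives (1).
\end{proof}

\begin{corollary}\label{noncontact}
If $\psi^k\nu^l$ is isotopic to a contactomorphism of $(Y,\xi)$, then $k=0$.
\end{corollary}

\begin{proof}
Let $g$ be such a contactomorphism and suppose that $k\neq0$. The knot
$c=\psi^k\nu^l(\ell)$ misses the attaching regions of $C$. So it lies in both $Y_0$ and
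$Y$, and its two copies are joined by a product annulus in $C$. In $Y_0$ it is
horizontal over a curve isotopic to $t_\gamma^k(\Gamma)$, and
$$i(t_\gamma^k(\Gamma),\Gamma)=|k|\,i(\gamma,\Gamma)^2=4|k|>0$$
by \cite[Proposition~3.2]{FM}. The maps $\psi$ and $\nu$ preserve $\partial_t$. Hence
$c$ with its vertical framing is isotopic in $Y$ to the Legendrian knot $g(\ell)$ with
its contact framing.

Take $\wt X$, $\pi$ and $\wt c$ from Proposition~\ref{slice}. Pulling $\pi$ back by the
retraction $C\to Y_0$ extends it to a finite covering $\wt C\to C$. The handles of $C$
lift, so $\wt C$ is a Weinstein cobordism from $(\partial\wt X,\pi^*\xi_0)$ to a finite
contact cover of $(Y,\xi)$. Thus $\wt X\cup\wt C$ is a Stein filling of this cover.

Starting from $\wt c$, lift the product annulus and then the isotopy from $c$ to
$g(\ell)$. We arrive at a Legendrian lift of $g(\ell)$. It bounds an embedded disk in
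$\wt X\cup\wt C$ which induces its contact framing. This contradicts
Theorem~\ref{benn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The $X_{m,n}$ with $m,n\geq1$ are homeomorphic Stein fillings of $(Y,\xi)$, all
homotopy equivalent to $\mathcal K$. If $\mathcal K$ is a point, then $Y$ is a homology
sphere. By Lemma~\ref{diffeo}, the diffeomorphism type of $X_{m,n}$ does not depend on
$n$.

Let $r$ be the index of $\mathcal T$ in $\pi_0\mathrm{Diff}(Y)$. Suppose that $r+1$ of
the fillings admit diffeomorphisms $f_0,\dots,f_r$ onto one of them. Two of the
restrictions to $Y$ lie in the same left coset of $\mathcal T$. So for some $i\neq j$
we obtain a diffeomorphism
$$f=f_j^{-1}f_i\colon X_{m,n}\to X_{m',n'}$$
whose restriction to $Y$ is isotopic to some $\psi^k\nu^l$. By Lemma~\ref{diffeo},
there is then a diffeomorphism $X_{m,n+k}\to X_{m',n'}$ whose restriction to $Y$ is
isotopic to the identity. Proposition~\ref{relative} gives $m=m'$. Hence each
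diffeomorphism type occurs for at most $r$ values of $m$.

Suppose in addition that all $f_i$ restrict to contactomorphisms. Then so does $f$, and
Corollary~\ref{noncontact} gives $k=0$. Now Proposition~\ref{relative} also gives
$n=n'$, which is impossible for two different members of the family. Hence at most $r$
of the fillings can be related to each other by diffeomorphisms restricting to
contactomorphisms.

We can therefore choose infinitely many values of $m$ giving pairwise non-diffeomorphic
manifolds. For each of them we can choose infinitely many values of $n$ such that no
two of the corresponding fillings are related in this way. After renumbering, (1)--(3)
hold. By Lemma~\ref{mcg}, varying the framings on $\Lambda$ yields infinitely many
pairwise non-diffeomorphic manifolds $Y$.
\end{proof}

Corollary~\ref{cor} follows by transporting the Stein structures of the $X_{1,n}$ to
$X_{1,1}$.

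\begin{remark}\label{limits}
The Stein structures of Corollary~\ref{cor} induce the contact structures
$\psi^k_*\xi$ on the boundary, for different integers $k$. These are contactomorphic,
as in \cite{Ii}, but by Corollary~\ref{noncontact} they are pairwise non-isotopic. Our
proof depends on this, so it says nothing about Stein structures which induce the very
same plane field on the boundary. It also does not compare the completions, because a
symplectomorphism of completions need not come from a diffeomorphism of the compact
domains. We leave the following open.
\end{remark}

\begin{question}
Is there a compact contractible 4-manifold with infinitely many Stein structures which
induce one and the same contact structure on the boundary and have pairwise
non-symplectomorphic completions?
\end{question}

\begin{thebibliography}{AEMS}

\bibitem[AM]{AM} S. Akbulut and R. Matveyev, {\em Exotic structures and adjunction
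inequality}, Turkish J. Math. {\bf 21} (1997), 47--53.

\bibitem[AR]{AR} S. Akbulut and D. Ruberman, {\em Absolutely exotic compact
4-manifolds}, Comment. Math. Helv. {\bf 91} (2016), 1--19.

\bibitem[AY]{AY} S. Akbulut and K. Yasui, {\em Infinitely many small exotic Stein
fillings}, J. Symplectic Geom. {\bf 12} (2014), 673--684.

\bibitem[AEMS]{AEMS} A. Akhmedov, J. Etnyre, T. Mark and I. Smith, {\em A note on Stein
fillings of contact manifolds}, Math. Res. Lett. {\bf 15} (2008), 1127--1132.

\bibitem[Ba]{Ba} R. \.I. Baykur, {\em Planar contact 3-manifolds with infinitely many
Stein fillings}, arXiv:2607.21303.

\bibitem[BV]{BV} R. \.I. Baykur and J. Van Horn-Morris, {\em Families of contact
3-manifolds with arbitrarily large Stein fillings}, with an appendix by S. Lisi and
C. Wendl, J. Differential Geom. {\bf 101} (2015), 423--465.

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, {\em From Stein to Weinstein and
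back}, AMS Colloquium Publications {\bf 59}, 2012.

\bibitem[CGH]{CGH} V. Colin, E. Giroux and K. Honda, {\em Finitude homotopique et
isotopique des structures de contact tendues}, Publ. Math. IH\'ES {\bf 109} (2009),
245--293.

\bibitem[El]{El} Y. Eliashberg, {\em Topological characterization of Stein manifolds of
dimension $>2$}, Internat. J. Math. {\bf 1} (1990), 29--46.

\bibitem[FM]{FM} B. Farb and D. Margalit, {\em A primer on mapping class groups},
Princeton University Press, 2012.

\bibitem[FS]{FS} R. Fintushel and R. Stern, {\em Knots, links, and 4-manifolds},
Invent. Math. {\bf 134} (1998), 363--400.

\bibitem[Fr]{Fr} M. Freedman, {\em The topology of four-dimensional manifolds},
J. Differential Geom. {\bf 17} (1982), 357--453.

\bibitem[Gi]{Gi} E. Giroux, {\em Structures de contact sur les vari\'et\'es fibr\'ees
en cercles au-dessus d'une surface}, Comment. Math. Helv. {\bf 76} (2001), 218--262.

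\bibitem[G1]{G1} R. Gompf, {\em Handlebody construction of Stein surfaces}, Ann. of
Math. {\bf 148} (1998), 619--693.

\bibitem[G2]{G2} R. Gompf, {\em Infinite order corks}, Geom. Topol. {\bf 21} (2017),
2475--2484.

\bibitem[G3]{G3} R. Gompf, {\em Infinite order corks via handle diagrams}, Algebr.
Geom. Topol. {\bf 17} (2017), 2863--2891.

\bibitem[He]{He} J. Hempel, {\em Residual finiteness for 3-manifolds}, Ann. of Math.
Stud. {\bf 111} (1987), 379--396.

\bibitem[HS]{HS} {\em Homotopy four-spheres I. Stein splittings and torus surgeries},
preprint, arXiv:2612.37055.

\bibitem[Ii]{Ii} N. Iida, {\em Stein structures not determined by the contact
boundary}, arXiv:2608.09361.

\bibitem[Jo]{Jo} K. Johannson, {\em Homotopy equivalences of 3-manifolds with
boundaries}, Lecture Notes in Math. {\bf 761}, Springer, 1979.

\bibitem[Ka]{Ka} Y. Kanda, {\em The classification of tight contact structures on the
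3-torus}, Comm. Anal. Geom. {\bf 5} (1997), 413--438.

\bibitem[KMT]{KMT} D. Kotschick, J. Morgan and C. Taubes, {\em Four-manifolds without
symplectic structures but with nontrivial Seiberg--Witten invariants}, Math. Res. Lett.
{\bf 2} (1995), 119--124.

\bibitem[LM]{LM} P. Lisca and G. Mati\'c, {\em Stein 4-manifolds with boundary and
contact structures}, Topology Appl. {\bf 88} (1998), 55--66.

\bibitem[LVW]{LVW} S. Lisi, J. Van Horn-Morris and C. Wendl, {\em On symplectic
fillings of spinal open book decompositions I: Geometric constructions},
arXiv:1810.12017.

\bibitem[Lu]{Lu} R. Lutz, {\em Structures de contact sur les fibr\'es principaux en
cercles de dimension trois}, Ann. Inst. Fourier {\bf 27} (1977), no.~3, 1--15.

\bibitem[Mc]{Mc} M. McLean, {\em Lefschetz fibrations and symplectic homology}, Geom.
Topol. {\bf 13} (2009), 1877--1944.

\bibitem[My]{My} R. Myers, {\em Excellent 1-manifolds in compact 3-manifolds}, Topology
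Appl. {\bf 49} (1993), 115--127.

\bibitem[Oz]{Oz} B. Ozbagci, {\em Contact 3-manifolds with infinitely many rational
homology ball Stein fillings}, arXiv:2610.34381.

\bibitem[OS]{OS} B. Ozbagci and A. Stipsicz, {\em Contact 3-manifolds with infinitely
many Stein fillings}, Proc. Amer. Math. Soc. {\bf 132} (2004), 1549--1558.

\bibitem[RR]{RR} A. Ray and D. Ruberman, {\em Four-dimensional analogues of Dehn's
lemma}, J. London Math. Soc. {\bf 96} (2017), 111--132.

\bibitem[Ri]{Ri} R. Riley, {\em A quadratic parabolic group}, Math. Proc. Cambridge
Philos. Soc. {\bf 77} (1975), 281--288.

\bibitem[Sm]{Sm} I. Smith, {\em Torus fibrations on symplectic four-manifolds}, Turkish
J. Math. {\bf 25} (2001), 69--95.

\bibitem[Te]{Te} Y. Teng, {\em Infinite order corks that admit Stein structures},
arXiv:2608.17462.

\bibitem[Th]{Th} W. Thurston, {\em The geometry and topology of three-manifolds},
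Princeton lecture notes, 1979.

\bibitem[Ze]{Ze} E. C. Zeeman, {\em Twisting spun knots}, Trans. Amer. Math. Soc.
{\bf 115} (1965), 471--495.

\end{thebibliography}

\end{document}
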